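\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathsf H}
\newcommand{\sd}{\mathsf d}
\newcommand{\sT}{\mathsf T}
\newcommand{\one}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{Bi-Lipschitz linearization of discrete optimal transport\\
with subpolynomial distortion}
\author{Claude}
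\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the uniform measures on $n$ points of $\R^d$, with the distance
$W_2$, embed into Hilbert space with distortion
$\exp(C(\log n)^{3/4}(\log\log n)^{1/4})=n^{o(1)}$. The constant is universal,
and there is no condition on the dimension, the diameter or the separation of
the points. Published bounds are polynomial in $n$, and the linearization by
Brenier maps is not Lipschitz even for $n=2$. We prove the same bound for the
space of all probability measures on an arbitrary $n$-point metric space.
The proofs first construct an embedding at finite resolution, and then combine
infinitely many scales of length and mass at a logarithmic cost. The
construction tests $\mu-\nu$ against functions that depend on $\mu$. Entropic
regularization makes this dependence stable, and complex kernels of negative
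type turn the resulting expression into a Hilbertian distance.
\end{abstract}

\section{Introduction and main results}

Let $\Phi$ map a class of probability measures into a Hilbert space. We say
that $\Phi$ has distortion at most $D$ if
\begin{equation}\label{eq:distortion}
W_2(\mu,\nu)\le\norm{\Phi(\mu)-\Phi(\nu)}\le D\,W_2(\mu,\nu)
\end{equation}
throughout the class. Linearized optimal transport \cite{WSBOR} takes
$\Phi(\mu)=T_\mu\in L^2(\rho)$, the Brenier map from a fixed source $\rho$.
The first inequality is then automatic, and a main purpose of quantitative
stability estimates is to replace the second. We ask how well $W_2$ can be
linearized when $\Phi$ is arbitrary.

For compact targets, M\'erigot, Delalande and Chazal \cite{MDC} and Delalande
and M\'erigot \cite{DM} showed that $\mu\mapsto T_\mu$ is H\"older, with
exponents $2/15$ and $1/6$. Wang and Wang \cite{WW1} used Moreau--Yosida
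regularization to treat a large class of sources, with exponents up to $1/4$
and explicit dependence on the dimension. The optimal exponent for uniform
sources on convex bodies is $1/3$ \cite{OpenAI}; see \cite{LM,Ruan,WW2} for
log-concave sources and \cite{LMer} for embeddings under moment conditions.
No source gives a finite $D$, even for targets with two atoms
(Remark~\ref{rem:couplings}).

Other maps do give a finite $D$ for uniform measures on $n$ points. This goes
back to Almgren \cite{Almgren}, and the growth of $D$ with $n$ is a basic
question about permutation-invariant representations of point clouds
\cite{BHS,Dym}. The published bounds that we know are polynomial. Dym,
Wellershoff, Tsoukanis, Levy and Balan \cite{Dym} obtain distortion of order
$n^2$, up to logarithms, by sorting one-dimensional projections. They also show
that this method cannot do better than order $\sqrt n$.

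For $W_1$ on an $n$-point metric space, random trees give an embedding into
$L^1$ with distortion $O(\log n)$ \cite{Charikar,IT,FRT}. These arguments do not
apply to $W_2$, which is not a function of $\mu-\nu$: the mass shared by the two
measures acts as a network through which the excess can move. Andoni, Naor and
Neiman \cite{ANN} used this effect to prove that $\cP_2(\R^3)$ has no uniform
or coarse embedding into Hilbert space.

Here we prove that the distortion is $n^{o(1)}$ for both standard
discretizations of optimal transport: equal weights at arbitrary positions, and
arbitrary weights at fixed positions.

We represent $W_2$ by a finite network with tolls, whose prices depend on $\mu$.
As in \cite{WW1}, a Moreau--Yosida envelope supplies a potential with Lipschitz
gradient. We then choose a short sequence of cheaper and cheaper tolls, by a
regularized problem that is stable in $\mu$. Each toll provides a family of test
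functions, and we express each family through the preceding one.

Several ingredients have precedents. Tolls are the dual variables of congested
transport \cite{CJS}, and their sequence is modeled on length-constrained
expander decompositions \cite{HRG}. Multiscale test functions of this kind are
used for $W_1$ in \cite{IT,Sherman}. Complex kernels were used to embed the
Heisenberg group by Lee and Naor \cite{LN}. Recursion over a few widely
separated scales follows Ostrovsky and Rabani \cite{OR}.

\paragraph{AI use}
This paper was written by an AI system.

\subsection{Main results}

Let $\mathcal E_n(\R^d)$ be the set of measures
$\frac1n\sum_{i=1}^n\delta_{x_i}$, where the points $x_i\in\R^d$ may coincide.
We call them point clouds. The letter $C$ denotes a universal constant, which
may change from line to line. For $n\ge3$, set
\[
D_n=\exp\bigl(C(\log n)^{3/4}(\log\log n)^{1/4}\bigr).
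\]

\begin{theorem}[Point clouds]\label{thm:clouds}
For every $n\ge3$ and every $d\ge1$, there is a map
$\Phi:\mathcal E_n(\R^d)\to\ell^2$ satisfying \eqref{eq:distortion} with
$D=D_n$.
\end{theorem}

\begin{theorem}[Finite metric spaces]\label{thm:finite}
For every metric space $X$ with at most $n$ points, $n\ge3$, there is a map
$\Phi:\cP(X)\to\ell^2$ satisfying \eqref{eq:distortion} with $D=D_n$.
\end{theorem}

Both statements hold at all scales. They impose no lower bound on the distances
between points, on the weights in Theorem~\ref{thm:finite}, or on
$W_2(\mu,\nu)$. We deduce them in Sections~\ref{sec:clouds}
and~\ref{sec:finite} from the following estimate, in which the size of the
underlying set enters only through the logarithm of a covering number.

\begin{proposition}[Finite resolution]\label{prop:resolution}
Let $X\subset\R^d$ be compact, with diameter at most one. Let $L\ge2$ and
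$e^{-L}\le\eta<1$, and suppose that $X$ is covered by at most $e^L$ balls of
radius $\eta$. For every integer $1\le k\le L$, there is
$F:\cP(X)\to\ell^2$ such that, with $\delta=W_2(\mu,\nu)$,
\[
\norm{F(\mu)-F(\nu)}\le\eta^{-C/k}L^{Ck^3}\delta
\]
for all $\mu,\nu$, and $\norm{F(\mu)-F(\nu)}\ge\delta$ whenever
$\delta\ge500\eta$.
\end{proposition}

\begin{remark}[Growth of the distortion]
The distortion must tend to infinity in both theorems, by
\cite[Theorem~1]{ANN} and approximation by discrete measures. We do not claim
that the exponent $3/4$ is optimal, and we do not study the cost of computing
$\Phi$.
\end{remark}

\subsection{Comparisons and dimension dependence}

The table collects the distortions of several linearizations.
\begin{center}
\begin{tabular}{@{}lll@{}}
\toprule
Class & Method & Distortion\\
\midrule
$\mathcal E_n(\R^d)$, $d\ge2$ & Brenier maps & $\infty$\\
$\mathcal E_n(\R^d)$ & Sorted projections \cite{Dym} & $\widetilde O(n^2)$\\
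$\mathcal E_n(\R^d)$ & Theorem~\ref{thm:clouds} & $n^{o(1)}$\\
$\cP(X)$, $|X|=n$ & Approximation by an ultrametric & at most $n$\\
$\cP(X)$, $|X|=n$ & Theorem~\ref{thm:finite} & $n^{o(1)}$\\
\bottomrule
\end{tabular}
\end{center}
The fourth line holds because $X$ is within a factor $n$ of an ultrametric, for
which $W_2^2$ is an $\ell^1$ distance.

\begin{remark}[Linearization by couplings]\label{rem:couplings}
The rotating atoms of \cite{MDC} exclude every linearization
$\mu\mapsto Y_\mu$ by random vectors of law $\mu$. Let $e_j\in\R^2$ be the unit
vector of angle $\pi j/m$, where $m\ge2$, and let $\mu_j$ be uniform on
$\pm e_j$. Write $Y_{\mu_j}=s_je_j$ with random signs $s_j$. Since
$\mu_m=\mu_0$, we have $s_m=-s_0$. Hence $s_j\ne s_{j+1}$ with probability at
least $1/m$ for some $j$. For this $j$, the $L^2$ distance is at least
$m^{-1/2}$, whereas $W_2(\mu_j,\mu_{j+1})\le\pi/m$.
\end{remark}

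We often truncate distances. The Gaussian kernel gives, for each $\rho>0$, a
map $\sT_\rho:\ell^2\to\ell^2$ with $\sT_\rho0=0$ and
$\norm{\sT_\rho u-\sT_\rho v}^2=\rho^2(1-e^{-\norm{u-v}^2/\rho^2})$. Thus
\begin{equation}\label{eq:trunc}
\tfrac12\min\{\norm{u-v},\rho\}\le\norm{\sT_\rho u-\sT_\rho v}
\le\min\{\norm{u-v},\rho\}.
\end{equation}

\begin{remark}[Continuous measures]
Let $X$ be a ball of diameter one in $\R^d$, and let $0<\alpha<1$. Apply
Proposition~\ref{prop:resolution} with $\eta=2^{-m}/500$, $L=C(dm+k)$ and $k$
large in terms of $\alpha$. The resulting map $F_m$ has Lipschitz constant at
most $(2d)^{C_\alpha}2^{(1-\alpha)m}$. Therefore
$\Phi=\bigoplus_{m\ge1}2\sT_{2^{1-m}}F_m$ satisfies
\[
W_2(\mu,\nu)\le\norm{\Phi(\mu)-\Phi(\nu)}\le(2d)^{C_\alpha}W_2(\mu,\nu)^\alpha
\]
on $\cP(X)$. The constant is polynomial in the dimension, as it is for Brenier
maps with $\alpha=1/3$ in \cite{WW2}.
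\end{remark}

\section{Reduction to a finite network}\label{sec:network}

Sections~\ref{sec:network}--\ref{sec:resolution} prove
Proposition~\ref{prop:resolution}. We first describe $W_2$ by tolls on a finite
set. We then select stable tolls and obtain an expression comparable to
$W_2^2$. Finally, we compare that expression with a squared Hilbertian distance.

We may assume that $\eta\le1/500$ and that $L$ exceeds a large universal
constant. We write $K$ for a quantity of the form $L^C$, and set
\[
B=\eta^{-1/k^2}L^{3k^2},\qquad r=4k^2,\qquad
h_i=B^{i-r}\quad(0\le i\le r),\qquad \eps=\eta^2.
\]
Then $K^r\le B^C$, $h_0\le\eta^4$ and $h_r=1$. The required Lipschitz constant
has the form $B^{Ck}$.

On a finite set, measures are row vectors and functions are column vectors. The
unit mass at $\xi$ is $\one_\xi$, and $\norm{m}_1$ is the total mass of $m\ge0$.
For vectors $u,u'\ge0$, $m>0$ and a real vector $b$, define
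\[
\sH(u,u')=\sum\bigl(\sqrt u-\sqrt{u'}\bigr)^2,\qquad
\cG(m,b)=\sum\frac{b^2}{m+|b|}.
\]
The squared Hellinger distance $\sH$ is jointly convex and homogeneous of degree
one. It is subadditive over products of probability measures. For
$\lambda\ge1$ we have $\cG(m,\lambda b)\le\lambda^2\cG(m,b)$, and
\begin{equation}\label{eq:dual}
\tfrac14\cG(m,b)\le\sup_{|\psi|\le1}\,(b\psi-m\psi^2)\le\cG(m,b).
\end{equation}
For the first inequality, take $\psi=b/(2m+2|b|)$. For the second, use
$2|b\psi|\le b^2/(m+|b|)+(m+|b|)\psi^2$ in each coordinate.

\begin{lemma}[Partitions of unity]\label{lem:partition}
Let $X$ and $\cZ$ be subsets of a metric space, and let $\lambda\ge1$. Suppose
that for each $x\in X$ the ball $B(x,\ell)$ contains at most $e^\lambda$ points
of $\cZ$, one of them within distance $\ell/2$ of $x$. Then there is a
$C\lambda/\ell$-Lipschitz map $\chi$ from $X$ to the nonnegative unit vectors of
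$\ell^2(\cZ)$ such that $\chi(x,z)=0$ when $\dist(x,z)\ge\ell$.
\end{lemma}

\begin{proof}
Put $u_x(z)=(e^{2\lambda(1-\dist(x,z)/\ell)}-1)_+$, so that
$\norm{u_x}\ge e^\lambda-1$, and let $\chi(x,\cdot)=u_x/\norm{u_x}$. It suffices
to consider $\tau=2\lambda\dist(x,x')/\ell\le1$. Then
$|u_x-u_{x'}|\le2\tau(1+u_x)$, and the left side has at most $2e^\lambda$
nonzero coordinates. Hence $\norm{u_x-u_{x'}}\le C\tau\norm{u_x}$.
\end{proof}

Let $\cZ$ be the set of centers of the cover of $X$. Put $\ell_p=2^{-p}$ for
$0\le p\le J$, where $2\eta\le\ell_J<4\eta$. Lemma~\ref{lem:partition} gives a
map $\chi_p$ at each scale $\ell_p$. Draw $x\sim\mu$, and then draw independent
labels $z_p$ with laws $\chi_p(x,\cdot)^2$. Let $\hat\mu$ be the law of
$\xi=(z_0,\dots,z_J)$. It is carried by
\[
\Omega=\{\xi\in\cZ^{J+1}:X_\xi\ne\emptyset\},\qquad
X_\xi=X\cap\bigcap_pB(z_p,\ell_p).
\]
The cardinality $N$ of $\Omega$ satisfies $\log N\le CL^2$.

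The cell $Q_p(\xi)$ of generation $p$ consists of the elements of $\Omega$ that
share the labels $z_0,\dots,z_p$ of $\xi$. Let $\cQ_p$ be the set of these
cells, and let $\cQ$ be the disjoint union of the $\cQ_p$. Fix a point $\xi_Q$
in each cell. For $Q\in\cQ_p$, define the price
\[
w_Q=\ell_p^2\hat\mu(Q)+\eps/|\cQ|.
\]
The vector $w$ belongs to
$\mathcal W=\{w:w_Q\ge\eps/|\cQ|,\ \norm w_1\le2\}$. Given a second measure
$\nu$, with prices $w'$, we write
\[
\delta=W_2(\mu,\nu),\qquad a=\hat\mu-\hat\nu,\qquad\Delta=\sH(w,w').
\]
The properties of $\sH$ and the Lipschitz bounds for $\chi_0,\dots,\chi_p$,
integrated against an optimal plan, give
\begin{equation}\label{eq:hellinger}
\ell_p^2\sum_{Q\in\cQ_p}\Bigl(\sqrt{\hat\mu(Q)}-\sqrt{\hat\nu(Q)}\Bigr)^2
\le K\delta^2,\qquad\Delta\le K\delta^2.
\end{equation}

A \emph{toll} is a vector $t\in[0,1]^{\cQ}$ such that $t_{Q_p(\xi)}$ is
nondecreasing in $p$ for each $\xi$. Define
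\[
c_t(\xi,\zeta)=\dist(X_\xi,X_\zeta)^2+
\sum_{p:\,Q_p(\xi)\ne Q_p(\zeta)}\ell_p^2\min\{t_{Q_p(\xi)},t_{Q_p(\zeta)}\},
\qquad m_t=\sum_Qw_Qt_Q\one_{\xi_Q}.
\]
Let $\sd_t$ be the shortest-path pseudometric on $\Omega$ with edge lengths
$c_t$. It is concave and nondecreasing in $t$, and $\sd_t\le3$. A cell of
generation $p$ has $\sd_t$-diameter at most $5\ell_p^2$, and cells of generation
$J$ are singletons.

\begin{lemma}[A regularized potential]\label{lem:potential}
If $\delta\ge500\eta$, there are a toll $s$ and a function $\varphi$ on
$\Omega$, $1$-Lipschitz for $\sd_s$, such that $\sum_Qw_Qs_Q\le\delta^2$ and
$a\varphi\ge\delta^2/C$.
\end{lemma}

\begin{proof}
Let $\phi$ be a proper lower semicontinuous convex function whose
subdifferential contains the support of an optimal plan. Its envelope
$\phi_1(z)=\inf_x\{\phi(x)+|z-x|^2/2\}$ is convex with $1$-Lipschitz gradient,
and $\nabla\phi_1(x+y)=y$ for $y\in\partial\phi(x)$ \cite[Chapter~12]{BC}.
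Hence $f(z)=\phi_1(2z)-|z|^2$ has a $2$-Lipschitz gradient. For $(x,y)$ in the
support of the plan, $\nabla f((x+y)/2)=y-x$. Expanding at this midpoint gives
\[
f(y)-f(x)\ge\tfrac12|x-y|^2,\qquad|\nabla f(x)|,\,|\nabla f(y)|\le2|x-y|.
\]
The function $g=|\nabla f|/2+21\ell_J$ is $1$-Lipschitz. It is at most $3$ on
$X$, and its norms in $L^2(\mu)$ and $L^2(\nu)$ are at most $6\delta/5$.

Let $\tau(\xi)$ be the first $p$ with $g(z_p)\ge21\ell_p$. Then
$1\le\tau\le J$, and $20\ell_\tau\le g\le44\ell_\tau$ on $X_\xi$. Define
$s_{Q_p(\xi)}=1$ if $\tau(\xi)\le p$, and $s_{Q_p(\xi)}=0$ otherwise. This is a
toll, and
\[
\sum_Qw_Qs_Q\le\tfrac43\E[\ell_\tau^2]+\eps\le\delta^2.
\]
Set $\varphi_0(\xi)=f(z_\tau)$. For $x\in X_\xi$, we have
$|\varphi_0(\xi)-f(x)|\le2g(x)\ell_\tau+\ell_\tau^2\le g(x)^2/9$. It follows
that $-a\varphi_0\ge\delta^2/6$.

Take $\xi,\zeta\in\Omega$ with $p=\tau(\xi)\ge\tau(\zeta)$. If
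$Q_p(\xi)=Q_p(\zeta)$, then $\varphi_0(\xi)=\varphi_0(\zeta)$. Otherwise the sum
in $c_s(\xi,\zeta)$ is at least $\ell_p^2$. For all $x\in X_\xi$ and
$x'\in X_\zeta$,
\[
|\varphi_0(\xi)-\varphi_0(\zeta)|\le C\bigl(|x-x'|^2+g(x)^2\bigr)
\le C\bigl(|x-x'|^2+\ell_p^2\bigr).
\]
Thus $|\varphi_0(\xi)-\varphi_0(\zeta)|\le Cc_s(\xi,\zeta)$, and we take
$\varphi=-\varphi_0/C$.
\end{proof}

\begin{lemma}[Testing against a slowly varying kernel]\label{lem:upper}
Let $t$ be a positive toll and $h>0$. Let $T$ be a positive Markov kernel on
$\Omega$ such that each $\log T(\cdot,\zeta)$ is $1/h$-Lipschitz for $\sd_t$.
Then $\cG(m_tT,h\,aT)\le K\delta^2$.
\end{lemma}

\begin{proof}
Draw $(x,x')$ from an optimal plan. Couple their labels $z_p,z_p'$ maximally,
independently for different $p$. Given $(x,x',\xi)$, the event $z_p\ne z_p'$
has probability $(1-\chi_p(x',z_p)^2/\chi_p(x,z_p)^2)_+$. The second moment of
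this variable is at most
$4\E\norm{\chi_p(x,\cdot)-\chi_p(x',\cdot)}^2\le K\delta^2/\ell_p^2$. A union
bound and the Cauchy--Schwarz inequality give, for $G\ge0$,
\begin{equation}\label{eq:crossing}
\E\bigl[G(\xi);\,Q_p(\xi)\ne Q_p(\xi')\bigr]
\le K\delta\,\ell_p^{-1}(\hat\mu G^2)^{1/2}.
\end{equation}

Let $|\psi|\le1$ and $u=T|\psi|\le1$. The assumption on $T$ implies
\[
h\,|T\psi(\xi)-T\psi(\xi')|
\le\min\{h,c_t(\xi,\xi')\}\,\bigl(u(\xi)+u(\xi')\bigr).
\]
Let $p_*$ be the first $p$ with $\ell_p^2\le h$, or $J$ if there is none. For
each $p$, put $q=\max\{p,p_*\}$ and $Q=Q_q(\xi)$. Monotonicity of the toll gives
\[
\min\{h,\ell_p^2t_{Q_p(\xi)}\}\le2\ell_p\ell_q\sqrt{t_Q};
\]
when $p<p_*$, bound the minimum by the geometric mean. The diameter bound for
$Q$ gives $u(\xi)\le e^5u(\xi_Q)$. Apply \eqref{eq:crossing} to
$G(\xi)=\ell_q\sqrt{t_Q}\,u(\xi_Q)$ and sum over $p$. Since
$\dist(X_\xi,X_{\xi'})\le|x-x'|$, we obtain
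\[
\E\bigl[\min\{h,c_t(\xi,\xi')\}\,u(\xi)\bigr]
\le\delta^2+K\delta\,(m_tu^2)^{1/2}.
\]
The same bound holds for $u(\xi')$, with $w'$ in place of $w$. As
$w'\le2w+2(\sqrt w-\sqrt{w'})^2$, this replaces $m_tu^2$ by at most
$2m_tu^2+2\Delta$. Now \eqref{eq:hellinger} and $u^2\le T\psi^2$ yield
$h\,aT\psi\le K\delta^2+m_tT\psi^2$. We conclude by \eqref{eq:dual}.
\end{proof}

\section{Stable tolls}\label{sec:tolls}

Consider sequences $\mathbf t$ of tolls
$1=t_0\ge t_1\ge\dots\ge t_k\ge\eps$. They form a compact convex set. Write
$\sd_j=\sd_{t_j}$. For $1\le i\le r$, define
\[
Z_{j,i}(\xi)=\sum_\zeta e^{-\sd_j(\xi,\zeta)/h_i}\in[1,N],\qquad
P_{j,i}(\xi,\zeta)=\frac{e^{-\sd_j(\xi,\zeta)/h_i}}{Z_{j,i}(\xi)}.
\]
Let $P_{j,r+1}=\Pi$ be the kernel with all entries $1/N$. For $0\le i\le r+1$,
set
\[
T_{j,i}=P_{j,1}\cdots P_{j,i},\qquad m_{j,i}=m_{t_j}T_{j,i},\qquad
\bar m_{j,i}=\Bigl(m_{j,0}+\sum_{p=0}^{r+1}m_{j-1,p}\Bigr)T_{j,i}.
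\]
Here $T_{j,0}$ is the identity $I$, and objects at level $-1$ are zero. Under
$P_{j,i}(\xi,\cdot)$ with $i\le r$,
\begin{equation}\label{eq:tail}
\mathbb P\bigl[\sd_j(\xi,\cdot)>uh_i\bigr]\le Ne^{-u}.
\end{equation}

\begin{lemma}[Products of kernels]\label{lem:products}
Fix $j$ and $\zeta$, and write $T_{[p,i]}=P_{j,p}\cdots P_{j,i}$ for
$1\le p\le i\le r$. Then $\log T_{[p,i]}(\cdot,\zeta)$ is $B^C/h_i$-Lipschitz
for $\sd_j$. If $p<i$, the standard deviation of $T_{[p+1,i]}(\cdot,\zeta)$
under $P_{j,p}(\xi,\cdot)$ is at most $B^C(h_p/h_i)T_{[p,i]}(\xi,\zeta)$.
\end{lemma}

\begin{proof}
Put $P=P_{j,p}$ and $\lambda=1+\log N$. Suppose that $\log f$ is
$\alpha$-Lipschitz and that $\alpha\lambda h_p$ is less than a small universal
constant. By \eqref{eq:tail}, the function $f/f(\xi)-1$ has norm at most
$C\alpha\lambda h_p$ in $L^2(P(\xi,\cdot))$. Therefore
\begin{equation}\label{eq:variance}
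|\log Pf(\xi)-\log f(\xi)|+\norm{f/Pf(\xi)-1}_{L^2(P(\xi,\cdot))}
\le C\alpha\lambda h_p.
\end{equation}
If $\sd_j(\xi,\xi')\le h_p$, then
$|P(\xi',\cdot)/P(\xi,\cdot)-1|\le C\sd_j(\xi,\xi')/h_p$, and so
\[
\biggl|\frac{Pf(\xi')}{Pf(\xi)}-1\biggr|
=\biggl|\sum_v\bigl(P(\xi',v)-P(\xi,v)\bigr)
\Bigl(\frac{f(v)}{Pf(\xi)}-1\Bigr)\biggr|\le C\alpha\lambda\,\sd_j(\xi,\xi').
\]
For larger distances, use the first term of \eqref{eq:variance}. In both cases
$\log Pf$ is $C\lambda\alpha$-Lipschitz.

The function $\log P_{j,i}(\cdot,\zeta)$ is $2/h_i$-Lipschitz. Downward
induction on $p$ gives the constant $2(C\lambda)^{i-p}/h_i\le B^C/h_i$ for
$T_{[p,i]}$. The smallness condition holds at each step because
$\lambda/B\le C/L$. The last assertion is contained in \eqref{eq:variance}.
\end{proof}

For any toll $s$, we measure the excess of $\sd_s$ over $\sd_j$ by
\[
e_{j,i}(\xi)=\frac1{h_i}\sum_\zeta P_{j,i}(\xi,\zeta)
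\bigl(\sd_s(\xi,\zeta)-\sd_j(\xi,\zeta)\bigr)_+\quad(1\le i\le r),
\qquad e_{j,r+1}=0.
\]
Since $t_0=1$, we have $e_{0,i}=0$.

\begin{proposition}[Choice of the tolls]\label{prop:tolls}
There is a map $w\mapsto\mathbf t$ on $\mathcal W$ with the following
properties. Primes denote the objects associated with $w'$.
\begin{enumerate}[(i)]
\item The last toll is cheap: $\norm{m_{k,0}}_1\le K\eps$.
\item For every toll $s$,
$\ \sum_{j,i}\bar m_{j,i-1}e_{j,i}\le B^{Ck}\sum_Qw_Qs_Q$.
\item For all $w,w'\in\mathcal W$,
\[
\sum_{j,Q}w_Q\,\sH(t_{j,Q},t'_{j,Q})+
\sum_{j,i,\xi}\bar m_{j,i-1}(\xi)\,
\sH\bigl(P_{j,i}(\xi,\cdot),P'_{j,i}(\xi,\cdot)\bigr)\le B^{Ck}\sH(w,w').
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{A regularized problem.}
Let $\sigma=(\sigma_{j,i})$, $0\le j\le k$, $0\le i\le r+1$, be a family of
nonnegative measures on $\Omega$. Put
$U_{j,i}=\log(N/Z_{j,i})\in[0,\log N]$ and $\Psi(t)=t\log(t/\eps)$. We maximize
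\begin{equation}\label{eq:objective}
\sum_{j=1}^k\biggl(\sum_{i=1}^r\sigma_{j,i-1}\log(1+U_{j,i})
-\sum_Qw_Q\Psi(t_{j,Q})\biggr)
\end{equation}
over $\mathbf t$. Write this as $\sum_\alpha\lambda_\alpha f_\alpha(\mathbf t)$,
where each coefficient $\lambda_\alpha$ is a coordinate of $\sigma$ or $w$. For
two sequences $\mathbf t,\mathbf t'$ with midpoint $\bar{\mathbf t}$, let
\[
\gamma_\alpha=f_\alpha(\bar{\mathbf t})
-\tfrac12\bigl(f_\alpha(\mathbf t)+f_\alpha(\mathbf t')\bigr).
\]
Concavity of $\sd_t$ gives $\bar Z\le\sqrt{ZZ'}\sum\sqrt{PP'}$, where we omit
$j,i,\xi$. Hence $\bar U\ge(U+U')/2+\sH(P,P')/2$. For the terms $\log(1+U)$,
this implies
\[
K\gamma_\alpha\ge\sH(P,P')+(U-U')^2.
\]
For the terms $-\Psi$, the identity $\Psi''(t)=1/t$ implies
$8\gamma_\alpha\ge\sH(t_{j,Q},t'_{j,Q})$. As $0\le\Psi'\le K$ on $[\eps,1]$,
both kinds of terms satisfy
$(f_\alpha(\mathbf t)-f_\alpha(\mathbf t'))^2\le K\gamma_\alpha$. In particular
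the maximizer, which exists by compactness, is unique.

Let $\mathbf t,\mathbf t'$ be the maximizers for $(\sigma,w)$ and
$(\sigma',w')$. Compare each with $\bar{\mathbf t}$ and add the two
inequalities. By the Cauchy--Schwarz inequality,
\[
\sum_\alpha(\lambda_\alpha+\lambda'_\alpha)\gamma_\alpha
\le\frac12\sum_\alpha(\lambda_\alpha-\lambda'_\alpha)
\bigl(f_\alpha(\mathbf t)-f_\alpha(\mathbf t')\bigr)
\le\Bigl(K\sH(\lambda,\lambda')
\sum_\alpha(\lambda_\alpha+\lambda'_\alpha)\gamma_\alpha\Bigr)^{1/2}.
\]
Consequently,
\begin{equation}\label{eq:argmax}
\sum_{j,Q}w_Q\sH(t_{j,Q},t'_{j,Q})+\sum_{j,i,\xi}\sigma_{j,i-1}(\xi)\,
\sH\bigl(P_{j,i}(\xi,\cdot),P'_{j,i}(\xi,\cdot)\bigr)
\le K\bigl(\sH(\sigma,\sigma')+\sH(w,w')\bigr).
\end{equation}

\emph{A fixed point.}
We need $\sigma$ to dominate a multiple of $\bar m$, which itself depends on the
maximizer. Let $\kappa=B^{3k}$ and $\theta=L^{-C_0}$, where $C_0$ is a large
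universal constant. Using the maximizer for $(\sigma,w)$, define
\[
\mathcal F_w(\sigma)_{j,0}=\theta m_{t_j}+\frac1\kappa\sum_p\sigma_{j-1,p},
\qquad
\mathcal F_w(\sigma)_{j,i}=\theta\sigma_{j,i-1}P_{j,i}\quad(1\le i\le r+1).
\]
We have
$\sH(uP,u'P')\le2\sH(u,u')+2\sum_\xi u(\xi)\sH(P(\xi,\cdot),P'(\xi,\cdot))$,
and similarly
$\sH(m_{t},m'_{t'})\le2\sH(w,w')+2\sum_Qw_Q\sH(t_Q,t'_Q)$. Thus
\eqref{eq:argmax} gives
\[
\sH\bigl(\mathcal F_w(\sigma),\mathcal F_{w'}(\sigma')\bigr)
\le(K\theta+\kappa^{-1})\bigl(\sH(\sigma,\sigma')+\sH(w,w')\bigr).
\]
The first factor is at most $1/2$. The metric $\sqrt{\sH}$ is complete, so
$\mathcal F_w$ has a unique fixed point $\sigma$. The fixed points satisfy
$\sH(\sigma,\sigma')\le\sH(w,w')$. We let $\mathbf t$ be the corresponding
maximizer.

At the fixed point, $\sigma_{j,i}=\theta^i\sigma_{j,0}T_{j,i}$. This gives first
$\sigma_{j,i}\ge\theta^{r+2}m_{j,i}$, and then
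\begin{equation}\label{eq:domination}
\bar m_{j,i}\le\kappa\theta^{-2r-3}\sigma_{j,i}\le B^{Ck}\sigma_{j,i}.
\end{equation}
Together with \eqref{eq:argmax}, this proves (iii).

\emph{Two comparisons.}
For $0\le u\le1$, the sequence $(1-u)t_j+u\max\{t_j,s\}$ is admissible. By
concavity and monotonicity, its distances are at least
$\sd_j+u(\sd_s-\sd_j)_+$. Letting $u\downarrow0$ in \eqref{eq:objective}, we get
\[
\sum_{j=1}^k\sum_{i=1}^r\sigma_{j,i-1}\frac{e_{j,i}}{1+U_{j,i}}
\le K\sum_Qw_Qs_Q.
\]
Now \eqref{eq:domination} proves (ii).

Finally, set $\Sigma_j=\sum_{l\ge j}\sum_i\norm{\sigma_{l,i}}_1$. For $j\ge1$,
compare $\mathbf t$ with the sequence in which $t_j,\dots,t_k$ are replaced by
$\eps$. Since $\Psi(t)\ge t-\eps$ and $\Psi(\eps)=0$,
\[
\sum_{l\ge j}\norm{m_{l,0}}_1\le K(\Sigma_j+\eps).
\]
The fixed-point equation therefore gives
$\Sigma_j\le2\theta K(\Sigma_j+\eps)+2\Sigma_{j-1}/\kappa$, and hence
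$\Sigma_j\le\eps+4\Sigma_{j-1}/\kappa$. It also gives $\Sigma_0\le1$, because
$\norm{m_{l,0}}_1\le2$. Thus $\Sigma_k\le2\eps+(4/\kappa)^k\le3\eps$, which
proves (i).
\end{proof}

We use these tolls from now on. Let $Y=\{0,\dots,r\}\times\Omega$, and regard
$m_j=(m_{j,i})_{i\le r}$ and $\bar m_j=(\bar m_{j,i})_{i\le r}$ as measures on
$Y$. Define linear maps $\mathsf A_j:\R^\Omega\to\R^Y$ and
$\mathsf R_j:\R^Y\to\R^\Omega$ by
\[
(\mathsf A_j\varphi)_i=\frac{(I-P_{j,i+1})\varphi}{h_i},\qquad
\mathsf R_j\psi=\sum_{i=0}^rh_iT_{j,i}\psi_i.
\]
By telescoping, $\mathsf R_j\mathsf A_j=I-\Pi$. Set
\[
b_j=a\mathsf R_j,\qquad\cG_j=\cG(m_j,b_j),\qquad
S_j=\mathsf A_j\mathsf R_{j+1}\quad(j<k).
\]
Both $a$ and $\mathsf A_j$ vanish on constants, so
\begin{equation}\label{eq:transfer}
b_jS_j=b_{j+1},\qquad S_j\mathsf A_{j+1}=\mathsf A_j.
\end{equation}
The map $\mathsf R_0$ does not depend on $\mu$. The next lemma controls the
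dependence introduced at each further level.

\begin{lemma}[Transfer between levels]\label{lem:transfer}
We have $\sH(m_j,m'_j)\le B^{Ck}\Delta$ for $j\le k$. For $j<k$, we can write
$S_j=S_j^+-S_j^-$, where the matrices $S_j^\pm\ge0$ depend only on $w$, have row
sums at most $B^C$, and satisfy
\[
m_jS_j^\pm\le B^C\bar m_{j+1},\qquad
\sum_{y,z\in Y}\sH\bigl(m_j(y)S_j^\pm(y,z),\,m'_j(y)(S_j^\pm)'(y,z)\bigr)
\le B^{Ck}\Delta.
\]
\end{lemma}

\begin{proof}
Join $w$ to $w'$ by the path along which $\sqrt w$ is affine. It stays in
$\mathcal W$. By Proposition~\ref{prop:tolls}(iii), the tolls are Lipschitz
along it, and hence so are all quantities below. Dots denote derivatives, taken
almost everywhere. Write $\cI(u)=\sum\dot u^2/u$, with the convention $0/0=0$.
Since $4\sH(u,u')\le\int_0^1\cI(u)$, it suffices to estimate $\cI$.

Let $I_{j,i}(\xi)=\cI(P_{j,i}(\xi,\cdot))$. Proposition~\ref{prop:tolls}(iii)
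and $\cI(w)=4\Delta$ give
\begin{equation}\label{eq:fisher}
\sum_j\cI(m_{j,0})+\sum_{j,i}\bar m_{j,i-1}I_{j,i}\le B^{Ck}\Delta.
\end{equation}
For a Markov kernel $P$, the chain rule for Fisher information reads
$\cI(uP)\le\cI(u)+\sum_\xi u(\xi)\cI(P(\xi,\cdot))$. It yields
$\cI(m_j)\le B^{Ck}\Delta$.

Fix a row $(i,\xi)$ of $S_j$ and a block $\{l\}\times\Omega$ of columns.
Abbreviate $P=P_{j,i+1}(\xi,\cdot)$ and $T_p=T_{j+1,p}$. The entries in question
form the vector
\[
S=\sum_\zeta P(\zeta)G_\zeta,\qquad
G_\zeta=\frac{h_l}{h_i}(\one_\xi-\one_\zeta)T_l.
\]
Introduce
\[
\bar G_\zeta=(\one_\xi+\one_\zeta)T_l,\qquad
R=\one_\xi+P+\Pi(\xi,\cdot),\qquad\bar S=RT_l,\qquad
\rho_\zeta=1+\frac{\sd_j(\xi,\zeta)}{h_i}.
\]
Since $\sd_{j+1}\le\sd_j$, Lemma~\ref{lem:products} gives the entrywise bound
\begin{equation}\label{eq:difference}
|(\one_\xi-\one_\zeta)T_p|
\le B^C\rho_\zeta\frac{h_i}{h_p}(\one_\xi+\one_\zeta)T_p\qquad(0\le p\le r),
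\end{equation}
the case $p=0$ being trivial. We also have
$P(\zeta)\rho_\zeta^2\le B^C(P(\zeta)+1/N)$. For $i=r$, this follows from
$\rho_\zeta\le4$. For $i<r$, put $u=\sd_j(\xi,\zeta)/h_{i+1}$, use
$P(\zeta)\le e^{-u}$, and distinguish whether $u\le2\log N$. Therefore
\begin{equation}\label{eq:majorant}
|G_\zeta|\le B^C\rho_\zeta\bar G_\zeta,\qquad
\sum_\zeta P(\zeta)\rho_\zeta^2\bar G_\zeta\le B^C\bar S,\qquad
|S|\le B^C\bar S.
\end{equation}

We next differentiate $G_\zeta$. With the notation of Lemma~\ref{lem:products}
at level $j+1$,
\[
\dot T_l=\sum_{p=1}^lT_{p-1}V_p,\qquad V_p=\dot P_{j+1,p}T_{[p+1,l]},
\]
where the empty product is the identity. The rows of $\dot P_{j+1,p}$ have sum
zero. The bound on the standard deviation in Lemma~\ref{lem:products} thus gives
\[
\sum_z\frac{V_p(v,z)^2}{T_{[p,l]}(v,z)}
\le B^C\Bigl(\frac{h_p}{h_l}\Bigr)^2I_{j+1,p}(v).
\]
For $p=l$ this holds by definition. Apply \eqref{eq:difference} to $T_{p-1}$,
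and then the Cauchy--Schwarz inequality in $v$ with weights
$(\one_\xi+\one_\zeta)T_{p-1}$. The ratios of scales multiply to
$(h_l/h_i)(h_i/h_{p-1})(h_p/h_l)=B$. We obtain
\[
\sum_z\frac{\dot G_\zeta(z)^2}{\bar G_\zeta(z)}
\le B^C\rho_\zeta^2\bigl(\Gamma(\xi)+\Gamma(\zeta)\bigr),\qquad
\Gamma=\sum_{p=1}^rT_{p-1}I_{j+1,p}.
\]
The Cauchy--Schwarz inequality in $\zeta$ and \eqref{eq:majorant} give,
entrywise,
\[
\frac{\dot S^2}{\bar S}\le B^C\sum_\zeta\biggl(
\frac{\dot P(\zeta)^2}{P(\zeta)}\bar G_\zeta
+P(\zeta)\frac{\dot G_\zeta^2}{\rho_\zeta^2\bar G_\zeta}\biggr).
\]
Summing, and using the chain rule for $\bar S$, we find
\begin{equation}\label{eq:row}
\sum\dot S^2/\bar S+\cI(\bar S)\le B^C\bigl(I_{j,i+1}(\xi)+R\Gamma\bigr).
\end{equation}

Define $S^\pm=B^C\bar S\pm S/2$, with the constant of the last bound in
\eqref{eq:majorant}. Then $\bar S\le S^\pm\le B^C\bar S$, so the row sums are
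at most $B^C$, and $\cI(S^\pm)$ also satisfies \eqref{eq:row}. When we sum over
the rows with weights $m_{j,i}(\xi)$, the vectors $R$ add up to
\[
\sum_{i=0}^r(m_{j,i}+m_{j,i+1}+m_{j,r+1})\le K\bar m_{j+1,0}.
\]
This proves $m_jS_j^\pm\le B^C\bar m_{j+1}$. By \eqref{eq:fisher}, it also
proves $\sum_ym_j(y)\cI(S_j^\pm(y,\cdot))\le B^{Ck}\Delta$. The product rule
and the bound on $\cI(m_j)$ finish the proof.
\end{proof}

\begin{proposition}[An expression for the distance]\label{prop:expression}
We have $\cG_j\le B^C\delta^2$ for all $j$. If $\delta\ge500\eta$, then
$\delta^2\le B^{Ck}\sum_j\cG_j$.
\end{proposition}

\begin{proof}
The block $i$ of $b_j$ is $h_iaT_{j,i}$. For $i\ge1$, apply
Lemmas~\ref{lem:products} and~\ref{lem:upper} with $h=h_i/B^C$. For $i=0$, we
have $m_{j,0}\ge\eps\ell_J^2\hat\mu\ge h_0\hat\mu$. This block therefore
contributes at most $4h_0\sH(\hat\mu,\hat\nu)\le K\delta^2$, by
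\eqref{eq:hellinger}.

For the converse, take $s$ and $\varphi$ from Lemma~\ref{lem:potential}, and
put $u_j=\mathsf A_j\varphi$. By \eqref{eq:tail} and
Lemma~\ref{lem:transfer}, there is $A=B^C$ that bounds the row sums of $|S_j|$
and satisfies
\[
|u_j(i,\xi)|\le A+Be_{j,i+1}(\xi).
\]
Let $v_j$ be the coordinatewise projection of $u_j$ onto
$[-A^{k+1-j},A^{k+1-j}]$. Then $v_0=u_0$. Set $\psi_j=v_j-S_jv_{j+1}$ for $j<k$,
and $\psi_k=v_k$. By \eqref{eq:transfer},
\[
a\varphi=b_0u_0=\sum_{j=0}^kb_j\psi_j,\qquad|\psi_j|\le2A^{k+1}.
\]
The vector $S_jv_{j+1}$ takes its values in the interval defining $v_j$. As the
projection is a contraction,
\[
|\psi_j|\le|u_j-S_jv_{j+1}|\le|S_j|\,|u_{j+1}-v_{j+1}|\qquad(j<k).
\]
Lemma~\ref{lem:transfer} and Proposition~\ref{prop:tolls}(i)--(ii) now give
\[
\sum_jm_j\psi_j^2\le B^{Ck}\Bigl(\sum_{j,i}\bar m_{j,i-1}e_{j,i}+\eps\Bigr)
\le B^{Ck}\delta^2.
\]
For $\lambda\ge2A^{k+1}$, apply \eqref{eq:dual} to $\psi_j/\lambda$. We obtain
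\[
\delta^2/C\le a\varphi\le\lambda\sum_j\cG_j+\lambda^{-1}B^{Ck}\delta^2.
\]
A choice $\lambda=B^{C'k}$, with $C'$ universal, absorbs the last term.
\end{proof}

\section{Finite resolution}\label{sec:resolution}

The quantity $\sum_j\cG_j$ is not a squared Hilbertian distance, since its test
functions depend on $\mu$. We will store each coordinate of $b_j$ as the
approximate imaginary part of a kernel.

Let $\cN$ be the cone of Hermitian kernels $\cK$ on $\cP(X)$ that vanish on the
diagonal and satisfy
$\sum c_\alpha\bar c_\beta\cK(\mu_\alpha,\mu_\beta)\le0$ whenever the complex
numbers $c_\alpha$ have sum zero. It is closed under conjugation and pointwise
limits. It contains $\Delta$, and it contains $\ii(u(\mu)-u(\nu))$ for every
real function $u$. We use two theorems of Schoenberg \cite[Chapter~3]{BCR}. If
$\cK\in\cN$, then $e^{-\lambda\cK}$ is positive definite for $\lambda>0$, and
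$\operatorname{Re}\cK(\mu,\nu)=\norm{F(\mu)-F(\nu)}^2$ for some map $F$ into a
Hilbert space.

In the next lemma, functions are evaluated at $\mu$, or at $\nu$ if they carry a
prime, and kernels are evaluated at $(\mu,\nu)$.

\begin{lemma}[Operations on kernels]\label{lem:kernels}
Let $\cK\in\cN$ and $V\ge2$. Let $m:\cP(X)\to[1/V,V]$ and
$s:\cP(X)\to[0,\infty)$. There are $\cK^s\in\cN$ and a real kernel
$\cK^\circ\in\cN$ such that, for all $\mu,\nu$ and all $b\in[-V,V]$,
\begin{gather}
|\cK^s-\ii sb|\le\sH(sm,s'm')+Cs\bigl(e+\cG(m,b)\bigr),\label{eq:multiply}\\
\cK^\circ\le C\cG(m,b)+Ce\log V,\qquad
\cG(m,b)\le C\cK^\circ+Ce\log V,\label{eq:extract}
\end{gather}
where $e=|\cK-\ii b|+\sH(m,m')$.
\end{lemma}

\begin{proof}
Put $q=\sqrt{mm'}$ and $z=\cK+\sH(m,m')/2$. Then $\operatorname{Re}z\ge0$ and
$|z-\ii b|\le e$. For $u\ge0$, the kernel
\[
G_u=\frac{q+u}{q+u+z}=(q+u)\int_0^\infty
e^{-\lambda u}e^{-\lambda m/2}e^{-\lambda m'/2}e^{-\lambda\cK}\,d\lambda
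\]
is positive definite and equals one on the diagonal. With $p=sm$, the kernels
\[
\cK^s=\frac{p+p'}2-\sqrt{pp'}\,G_0,\qquad
\cK^\circ=\operatorname{Re}\int_0^V(1-G_u)\,du
\]
therefore belong to $\cN$.

Write $\omega=1-G_0=z/(q+z)$, so that $|\omega|\le1$ and
$\cK^s=\sH(p,p')/2+\sqrt{pp'}\,\omega$. Young's inequality gives
\[
|\cK^s-\ii sb|\le\sH(p,p')+s\bigl(m|\omega|^2+|m\omega-\ii b|\bigr).
\]
We claim that the last bracket is at most $C\beta$, where $\beta=e+\cG(m,b)$. By
homogeneity, assume $m=1$. If $\beta\ge1/100$, use $|\omega|\le1$ and
$|b|\le1+\beta$. Otherwise $|b|\le2\sqrt\beta$, $|z|\le3\sqrt\beta$ and
$|q-1|\le\sqrt\beta$, so $\omega=z(1+O(\sqrt\beta))=\ii b+O(\beta)$. This proves
\eqref{eq:multiply}.

The function $z\mapsto z/(q+u+z)$ is $1/(q+u)$-Lipschitz on the right
half-plane. Hence $\cK^\circ$ differs by at most $e\log(1+V^2)$ from
\[
\int_0^V\frac{b^2}{(q+u)^2+b^2}\,du.
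\]
As $q,|b|\le V$, this integral is within a universal factor of $\cG(q,b)$. If
$1/4\le m'/m\le4$, then $\cG(q,b)$ and $\cG(m,b)$ are within a factor two.
Otherwise they differ by at most $\max\{q,m\}\le4\sH(m,m')$. This proves
\eqref{eq:extract}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:resolution}]
The diagonal entries of $P_{j,i}$ are at least $1/N$. Hence
$\eps^2|\cQ|^{-1}N^{-r}\le m_j(y)\le2$ for $y\in Y$. Also $|b_j(y)|\le1$. We may
therefore apply Lemma~\ref{lem:kernels} with $m=m_j(y)$ and $\log V\le K$.

Since $\mathsf R_0$ is independent of $\mu$, the kernel $\cK_{0,y}=\ii b_0(y)$
belongs to $\cN$. Define recursively
\[
\cK_{j+1,z}=\sum_{y\in Y}\Bigl(\cK_{j,y}^{S_j^+(y,z)}
+\overline{\cK_{j,y}^{S_j^-(y,z)}}\Bigr)\in\cN,
\]
and put
\[
\cK_j^\circ=\sum_y\cK_{j,y}^\circ,\qquad
E_j=\sum_y|\cK_{j,y}-\ii b_j(y)|+\sH(m_j,m'_j).
\]
By \eqref{eq:transfer}, \eqref{eq:multiply} and Lemma~\ref{lem:transfer},
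\[
E_0\le B^{Ck}\Delta,\qquad E_{j+1}\le B^C(E_j+\cG_j)+B^{Ck}\Delta.
\]
By \eqref{eq:extract}, $\cK_j^\circ\le K(\cG_j+E_j)$ and
$\cG_j\le K(\cK_j^\circ+E_j)$. In particular, the recursion also holds with
$\cK_j^\circ$ in place of $\cG_j$. Iterating each version at most $k$ times
shows that
\[
\Delta+\sum_j\cK_j^\circ\qquad\text{and}\qquad\Delta+\sum_j\cG_j
\]
are within a factor $B^{Ck}$ of each other. The first is a real kernel in
$\cN$, so it has the form $\norm{F(\mu)-F(\nu)}^2$. The second is estimated by
\eqref{eq:hellinger} and Proposition~\ref{prop:expression}. Multiplying $F$ by
$B^{Ck}$ gives both required bounds. The image of $F$ is separable, so we may
take the target to be $\ell^2$.
\end{proof}

We will use Proposition~\ref{prop:resolution} with $\eta=n^{-50}$,
$L\le C(\log n)^2$ and $k=\lceil(\log n/\log\log n)^{1/4}\rceil$. The Lipschitz
constant $D$ is then of the form $D_n$.

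\section{Point clouds}\label{sec:clouds}

A cloud can have structure at order $n$ different scales, so a plain sum over
the scales would lose a power of $n$. We arrange that each scale sees only the
relative motion of the clusters that merge near it. These motions are
orthogonal for well-separated scales.

Let $\chi$ take values in the nonnegative unit vectors of $\ell^2(\cZ)$, and let
$G=\b igoplus_z\chi(\cdot,z)\,\sT_\rho g_z$. Suppose that $g_z$ is defined at
$x$ and $y$ for every $z$ with $\chi(x,z)+\chi(y,z)>0$. Taking the maximum over
these $z$, we have
\begin{multline}\label{eq:glue}
\biggl|\norm{G(x)-G(y)}-\Bigl(\sum_z\chi(x,z)^2
\norm{\sT_\rho g_z(x)-\sT_\rho g_z(y)}^2\Bigr)^{1/2}\biggr|\\
\le\norm{\chi(x,\cdot)-\chi(y,\cdot)}\,\max_z\min\{\rho,\norm{g_z(y)}\}.
\end{multline}

For $x,y\in(\R^d)^n$, write $W(x,y)=\min_\pi|x-\pi y|$, where $\pi$ permutes the
points. This is $\sqrt n$ times the distance $W_2$ between the clouds. The
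$s$-clusters of $x$ are the connected components of the graph on
$\{1,\dots,n\}$ with edges $|x_i-x_j|\le s$. Let $E_s^x$ be the orthogonal
projection of $(\R^d)^n$ that averages over each $s$-cluster. These projections
decrease with $s$, and $E_\infty$ averages over all points.

The partition changes at fewer than $n$ positive values of $s$. If $c$ is the
largest such value not exceeding $s$, or $0$ if there is none, then
$|x-E_s^xx|\le n^{3/2}c$. Summing geometric series gives
\begin{equation}\label{eq:critical}
\sum_{s\in2^{\mathbb Z}}\frac{|x-E^x_{\lambda s}x|}s\le2n^{5/2}\lambda
\qquad(\lambda>0).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:clouds}]
Repeating each point a fixed number of times, we may assume that $n$ is large.
We may also assume that $d=\lceil C\log n\rceil$. Indeed, let $\Lambda$ be a
Gaussian linear map into this dimension, with $\E|\Lambda v|^2=|v|^2$. Then
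$\E W(\Lambda x,\Lambda y)^2\le W(x,y)^2$. With probability at least $1/2$, none
of the $n^2$ vectors $x_i-y_j$ is shortened by more than a factor two. On this
event, $W(\Lambda x,\Lambda y)\ge W(x,y)/2$. Thus $x\mapsto\Phi(\Lambda x)$,
viewed in $L^2$ of the randomness, loses only a constant factor. We now have
$d,D\le n$. Put $M=n^{10}$.

\emph{Smooth local maps.}
For each $q\le n$, there is a permutation-invariant map
$f_q:(\R^d)^q\to\ell^2$ that is $D$-Lipschitz, has an $M^5$-Lipschitz
derivative, and satisfies
\begin{equation}\label{eq:local}
\norm{f_q(x)-f_q(y)}\ge W(x,y)-M^{-3}
\end{equation}
when all points lie in $\overline B(0,M)$. To construct it, project the points
onto this ball and apply Proposition~\ref{prop:resolution}, rescaled, with
$\eta=M^{-5}$. Then convolve on $(\R^d)^q$ with a Gaussian of standard deviation
$M^{-4}$. This moves the map by at most $D\sqrt{nd}\,M^{-4}$ and makes its
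derivative $DM^4$-Lipschitz.

For $s\in2^{\mathbb Z}$, choose a maximal $s/2$-separated set $\cZ_s$ for $W$.
A $W$-ball of radius $s$ contains at most $5^{nd}$ of its points.
Lemma~\ref{lem:partition} gives a map $\chi_s$ with Lipschitz constant
$Cn^2/s$. If $z\in\cZ_s$ and $W(x,z)<2s$, label $x$ so that $|x-z|<2s$, and
define
\[
g_{s,z}(x)=(E^z_{5s}-E^z_{22s})x\ \oplus\
\bigoplus_As\Bigl(f_{|A|}\bigl((x-E^z_{5s}x)_A/s\bigr)-f_{|A|}(0)\Bigr).
\]
Here $A$ runs over the $5s$-clusters of $z$. Two admissible labelings differ by
a permutation preserving each $A$, so $g_{s,z}$ is well defined. Comparing the
clusters of $x$ and $z$ gives
\begin{equation}\label{eq:nested}
E^x_s\ge E^z_{5s}\ge E^x_{9s}\ge E^x_{18s}\ge E^z_{22s}\ge E^x_{26s}.
\end{equation}
Set
\[
G_s=\bigoplus_{z\in\cZ_s}\chi_s(\cdot,z)\,\sT_{s/M}g_{s,z},\qquad
\Phi(x)=E_\infty x\oplus\bigoplus_sG_s(x).
\]

\emph{Upper bound.}
We estimate the rate of change at $x$ in a direction $v$. Let $E=E^z_{5s}$,
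$E'=E^x_{sM^{-6}}$, $u=(I-E)x/s$ and $f=\bigoplus_Af_{|A|}$. The permutations
within the clusters defining $E'$ preserve $f$ and fix $E'u$. Averaging over
them shows that the derivative of $f$ at $E'u$ vanishes on the range of $I-E'$.
We have $|u-E'u|=|x-E'x|/s$. Splitting $(I-E)v=(E'-E)v+(I-E')v$ and using
\eqref{eq:nested}, we get
\[
\norm{\partial_vg_{s,z}(x)}
\le2D\,\bigl|(E^x_{sM^{-6}}-E^x_{26s})v\bigr|
+M^5\frac{|x-E^x_{sM^{-6}}x|}s\,|v|.
\]
By orthogonality and \eqref{eq:critical}, the squares of these bounds sum over
$s$ to at most $CD^2(\log n)|v|^2$.

For the error in \eqref{eq:glue}, note that
$\norm{g_{s,z}(x)}\le2D|x-E^x_{26s}x|$. Bound the square of the minimum by the
product of its two arguments. By \eqref{eq:critical}, the squared errors sum to
at most
\[
Cn^4|v|^2\sum_s\frac{D\,|x-E^x_{26s}x|}{Ms}\le C|v|^2.
\]
Integrating along segments, we see that every finite partial sum of $\Phi$ is
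$CD\sqrt{\log n}$-Lipschitz for $W$. Since $G_s(0)=0$, the full sum converges
and satisfies the same bound.

\emph{Lower bound.}
Label $x$ and $y$ so that $v=y-x$ has norm $W(x,y)>0$. Choose a dyadic $s_0$
with $M^2|v|\le s_0<2M^2|v|$. For $s\ge s_0/16$, formula \eqref{eq:glue}
applies, with error at most $Cn^2|v|/M$. Moreover
$\norm{g_{s,z}(x)-g_{s,z}(y)}\le2D|v|\le s/M$, so the truncation loses at most a
factor two. The linear component of $g_{s,z}$ and \eqref{eq:nested} give
\[
\norm{G_s(x)-G_s(y)}\ge\tfrac12\bigl|(E^x_{9s}-E^x_{18s})v\bigr|-Cn^2|v|/M.
\]
The identity matching is optimal within each cluster $A$, and centering does not
change the optimal matchings. Hence \eqref{eq:local} and \eqref{eq:nested} give
\[
\norm{G_{s_0}(x)-G_{s_0}(y)}\ge\tfrac12\bigl|(I-E^x_{s_0})v\bigr|-Cn^2|v|/M.
\]
On the other hand,
\[
|v|^2\le\bigl|(I-E^x_{s_0})v\bigr|^2
+\sum_{s\ge s_0/16}\bigl|(E^x_{9s}-E^x_{18s})v\bigr|^2+|E_\infty v|^2,
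\]
and the sum has fewer than $n$ nonzero terms. It follows that
\[
|v|^2\le C\norm{\Phi(x)-\Phi(y)}^2+Cn^5M^{-2}|v|^2.
\]
We absorb the last term and rescale $\Phi$.
\end{proof}

\section{Finite metric spaces}\label{sec:finite}

We may again assume that $n$ is large, and we keep $M=n^{10}$. We first treat
all scales of mass, and then all scales of length.

\begin{lemma}[Arbitrary weights]\label{lem:weights}
Theorem~\ref{thm:finite} holds if all nonzero distances in $X$ lie in $[1/M,1]$.
\end{lemma}

\begin{proof}
Write $\delta=W_2(\mu,\nu)$ and $\alpha=\norm{\mu-\nu}_1$. Then
$\alpha/(2M^2)\le\delta^2\le\alpha$.

By Bourgain's theorem \cite{Bourgain}, $X$ embeds into Euclidean space with
distortion $C\log n$. Proposition~\ref{prop:resolution} therefore gives a
$D$-Lipschitz map $F$ with $\norm{F(\mu)-F(\nu)}\ge\delta-M^{-4}$, where
$D\le n$ is of the form $D_n$. Let $\widetilde F(\mu)$ be the expectation of
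$F$ at the empirical measure of $M^{20}$ independent samples from $\mu$. Then
$\norm{\widetilde F-F}\le D(n/M^{20})^{1/4}\le M^{-4}$. Coupling the samples
optimally, for $W_2$ or for total variation, we obtain
\[
\delta-3M^{-4}\le\norm{\widetilde F(\mu)-\widetilde F(\nu)}
\le\min\{D\delta,M^{21}\alpha\}.
\]

Fix a dyadic $m\le4M^2$ and a vector $q$ of nonnegative integers indexed by $X$.
Consider the measures with $|\mu(x)/m-q_x|<2$ for all $x$, and remove a fixed
part of their mass:
\[
u_\mu=\mu/m-(q-3n)_+\ge0.
\]
The total mass $\Sigma$ of $u_\mu$ depends only on $m$ and $q$, and
$1/(4M^2)\le\Sigma\le4n^2$. For two such measures,
\[
m\Sigma\,W_2(u_\mu/\Sigma,u_\nu/\Sigma)^2=\delta^2.
\]
Adding the removed mass to the diagonal of a plan proves one inequality. For the
other, the off-diagonal part of an optimal plan from $\mu$ to $\nu$ has no
cycle. It thus splits into paths of total mass $\alpha/2<2nm$. The diagonal
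entry at $x$ is consequently at least $m(q_x-3n)_+$, and this amount can be
subtracted.

It follows that $g_{m,q}(\mu)=\sqrt{m\Sigma}\,\widetilde F(u_\mu/\Sigma)$
satisfies
\begin{equation}\label{eq:chart}
\delta-6nM^{-4}\sqrt m\le\norm{g_{m,q}(\mu)-g_{m,q}(\nu)}
\le\min\{D\delta,2M^{22}\alpha/\sqrt m\}.
\end{equation}
Let $\vartheta(t)=\cos(\pi t/2)$ on $[-1,1]$, and $\vartheta=0$ elsewhere. The
formula $\chi_m(\mu,q)=\prod_x\vartheta(\mu(x)/m-q_x)$ defines unit vectors with
$\norm{\chi_m(\mu,\cdot)-\chi_m(\nu,\cdot)}\le2\alpha/m$. Set
\[
G_m=\bigoplus_q\chi_m(\cdot,q)\,\sT_{\sqrt m/M}g_{m,q},\qquad
\Phi=\bigoplus_mG_m.
\]

The scales $m\le\alpha$ contribute at most $\sum4m/M^2\le C\delta^2$ to
$\norm{\Phi(\mu)-\Phi(\nu)}^2$. For $m>\alpha$, formula \eqref{eq:glue} applies
with error at most $2\alpha/(M\sqrt m)$. The squared errors sum to at most
$C\delta^2$. Use the first upper bound in \eqref{eq:chart} for
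$m\le M^{46}\alpha$, and the second for larger $m$. The total is at most
$CD^2(\log n)\delta^2$.

For the lower bound, take $M^2\alpha\le m<2M^2\alpha$. Then
$\sqrt m/M\ge\delta$, and the errors in \eqref{eq:glue} and \eqref{eq:chart} are
at most $C\delta/M$. Hence $\norm{G_m(\mu)-G_m(\nu)}\ge\delta/4$, and $4\Phi$ is
the required map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Denote the metric of $X$ by $\varrho$. We use the contraction of short distances
familiar from \cite{Matousek}. For $s\in2^{\mathbb Z}$, give a pair of points
length $0$ if $\varrho\le s/M$, and length $\min\{\varrho,s\}$ otherwise. The
associated shortest-path pseudometric $\varrho_s$ has its nonzero values in
$[s/M,s]$, and
\[
\min\{\varrho,s\}-ns/M\le\varrho_s\le\min\{\varrho,s\},\qquad
\sum_s\varrho_s^2\le C(\log n)\varrho^2.
\]
Let $\delta_s$ be the distance $W_2$ between $\mu$ and $\nu$ for $\varrho_s$. We
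claim that
\begin{equation}\label{eq:lengths}
\delta^2/4\le\sum_s\delta_s^2\le C(\log n)\delta^2.
\end{equation}
The upper bound follows by integration against an optimal plan $\pi$ for
$\varrho$.

For the lower bound, let $\pi_s$ be optimal for $\varrho_s$. Between two copies
of $X$, send mass forward along $\pi$ and backward along $\pi_s$. Decompose this
circulation into simple cycles, each with at most $n$ arcs in either direction.
Mark the forward arcs with $s/(2n)<\varrho\le s/n$.

Consider a cycle with a marked arc. Let $a^2$ be the sum of $\varrho^2$ over its
marked arcs, and let $b^2$ be the sum of $\varrho_s^2$ over its backward arcs.
If some backward arc has $\varrho\ge s$, then $b\ge s/2\ge a$. Otherwise, the
cyclical monotonicity of $\pi$ gives
\[
a\le b+n^{3/2}s/M\le b+a/2.
\]
In both cases $a^2\le4b^2$. Summing over the cycles, with their masses, bounds
the cost of the marked arcs by $4\delta_s^2$. Every arc of positive length is
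marked for exactly one $s$. This proves \eqref{eq:lengths}.

Apply Lemma~\ref{lem:weights}, after rescaling, to the metric quotient of each
$(X,\varrho_s)$. Translate the resulting maps so that they vanish at a fixed
measure. By \eqref{eq:lengths}, twice their direct sum satisfies
\eqref{eq:distortion} with a constant of the form $D_n$.
\end{proof}

\end{document}
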